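\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\begin{titlepage}
\title{\bf Hard Graphs for Linear Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\thispagestyle{empty}

\begin{abstract}
A \emph{secret-sharing scheme for a graph} gives a share to each vertex, so that the endpoints of any edge can recover the secret while an independent set learns nothing. Linear schemes of this kind are the same as monotone span programs for monotone $2$-DNFs. Beimel, G\'al and Paterson (FOCS '95) showed that some $n$-vertex graphs require linear schemes of total share size $\Omega(n^{3/2})$. The exponent $3/2$ is known to suffice for almost all graphs, and also for all graphs if privacy is required only against non-adjacent pairs.

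We show that it does not suffice in general. There are $n$-vertex graphs for which every linear scheme, over every field, has total share size at least $n^{5/3-o(1)}$. As a consequence, fully robust linear conditional disclosure of secrets on a domain of size $n$ can require messages of length $n^{2/3-o(1)}$, whereas $O(\sqrt n)$ is always enough without robustness.

The proof uses the sparse-basis method that Golovnev, Regev and Weinstein introduced to determine the minrank of random graphs. The method shows that the rank of every matrix supported on a random graph is determined, up to a logarithmic factor, by its zero pattern. We apply this fact to many induced subgraphs at once, arranged along a Ruzsa--Szemer\'edi graph.
\end{abstract}
\end{titlepage}

\section{Introduction}

In \emph{graph secret sharing}, a dealer holds a secret and the parties are the $n$ vertices of a graph $G$. The dealer tosses coins and hands each party a share. A set of parties that contains an edge of $G$ must be able to recover the secret. For any other set, the joint distribution of the shares must not depend on the secret. For example, if $G$ is complete bipartite and the secret is $x\in\F$, the dealer can give a random $r\in\F$ to every vertex on one side and $x+r$ to every vertex on the other.

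This scheme is \emph{linear}: the secret is one element of a field $\F$, and each share is a list of linear forms in the secret and the dealer's random field elements. The \emph{total share size} is the number of field elements handed out. Linearity lets the parties add shared secrets without communicating, and many applications depend on it. Linear schemes are equivalent to \emph{monotone span programs}~\cite{KW93,Bei96}, so their size is also a basic measure in monotone complexity.

Using the example once for each edge gives total share size $O(n^2)$ for every graph, and a covering by complete bipartite graphs gives $O(n^2/\log n)$~\cite{EP97}. In the other direction, Beimel, G\'al and Paterson~\cite{BGP95} proved a lower bound of $\Omega(n^{3/2})$ in 1995. Their bound is proportional to the number of edges of a graph without $4$-cycles, and such a graph has only $O(n^{3/2})$ edges. To our knowledge, no larger lower bound has been obtained since, even for a non-explicit graph.

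The question of which graphs are hard was taken up in~\cite{BFM12,BF20}, and several results point to $3/2$ as the right exponent. If privacy is required only against non-adjacent \emph{pairs}, every graph has a linear scheme of size $O(n^{3/2})$~\cite{GKW15}, and this matches a counting lower bound~\cite{BFMP17}. With full privacy, Beimel and Farr\`as~\cite{BF20} showed that almost all graphs have linear schemes of size $\tilde O(n^{3/2})$. For arbitrary access structures, Nir~\cite{Nir26} recently proved that the worst case for linear schemes has the same exponent as the typical case, namely the one given by counting. This leaves the following question.

\begin{quote}
\emph{Does every $n$-vertex graph have a linear secret-sharing scheme of total share size $n^{3/2+o(1)}$?}
\end{quote}

\noindent We show that the answer is no.

\begin{theorem}[Main theorem, informal]\label{thm_informal}
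There are $n$-vertex bipartite graphs for which every linear secret-sharing scheme, over every field, has total share size at least
\[ n^{5/3-o(1)} \; . \]
\end{theorem}

Corollary~\ref{cor_main} gives the precise bound. It follows from Theorem~\ref{thm_main}, which also covers schemes with weaker privacy. Unlike the graphs of~\cite{BGP95}, ours are not explicit. We do not determine the worst-case exponent, which now lies between $5/3$ and $2$. Section~\ref{sec_tight} shows that $5/3$ is optimal for the independent sets that our proof uses.

Our main tool comes from index coding. The \emph{minrank} of a graph is the least rank of a matrix that is nonzero on the diagonal and zero on the non-edges. Golovnev, Regev and Weinstein~\cite{GRW16} proved that a random graph has minrank $\Theta(n/\log n)$ over small fields. Their idea is that a low-rank matrix has a principal submatrix with sparse row and column bases, and that such submatrices are few enough for a union bound. Alon, Balla, Gishboliner, Mond and Mousset~\cite{ABGMM20} extended the result to all fields by counting zero patterns, using~\cite{RBG01,Nel18}. Lemma~\ref{lem_hereditary} below is a variant of these results, proved by their method. Our contribution is the graph construction and the argument that turns that lemma into a bound on share size.

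\subsection{Connections to conditional disclosure of secrets}\label{sec_cds}

In \emph{conditional disclosure of secrets} (CDS)~\cite{GIKM00} for a predicate $f\colon[n]\times[n]\to\{0,1\}$, Alice holds $u$, Bob holds $v$, and both know a secret and a common random string. Each sends one message to a referee who knows $u$ and $v$. The referee should learn the secret if $f(u,v)=1$, and nothing otherwise. Every predicate has a linear protocol with messages of $O(\sqrt n)$ field elements~\cite{GKW15}.

Applebaum, Beimel, Nir and Peter~\cite{ABNP20} introduced \emph{robust} CDS as a tool for general secret sharing. Here the referee may see the messages for a set $X$ of Alice's inputs and a set $Y$ of Bob's inputs, all computed from the same random string. Privacy must hold if $f$ vanishes on $X\times Y$. The protocol is \emph{fully robust} if this is guaranteed for sets of all sizes.

The messages of such a protocol are shares for the bipartite graph of $f$. Theorem~\ref{thm_main} therefore gives, for each $t\le n^{2/3}$, a predicate for which linear protocols that are robust whenever $|Y|\le t$ need messages of length $t\cdot n^{-o(1)}$. In particular, full robustness raises the worst-case message length of linear CDS from $O(\sqrt n)$ to at least $n^{2/3-o(1)}$.

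\subsection{Proof overview of Theorem~\ref{thm_informal}}

In this informal overview we ignore factors of $n^{o(1)}$. The graph has sides $A$ and $B$ of size $n$. The share of a vertex $w$ is a space $U_w$ of linear forms, and we assume that all these spaces have dimension $d$. The goal is to show $d\gtrsim n^{2/3}$.

We first explain how minrank gives $d\gtrsim\sqrt n$ for a random graph. Each edge $(u,v)$ writes the secret as the sum of a form $z_{uv}\in U_u$ and a form in $U_v$. Modulo the secret, $z_{uv}$ lies in both spaces. Sample slightly more than $d$ vertices of $B$. At each $u\in A$, the edges to the sample span most of the other edges. So most edge vectors lie in a space of dimension about $d^2$. On the other hand, privacy yields a linear map $\Phi$ that sends $z_{uv}$ to a vector in $\F^A$ that is supported on the neighbors of $v$ and has a $1$ in coordinate $u$. Along a large matching, these vectors form a matrix with unit diagonal and with zeros at the non-edges. Its rank is about $n$, and hence $d^2\gtrsim n$.

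This cannot be improved for a uniformly random graph, by~\cite{BF20}. We instead split $B$ into $L$ blocks of size $t=n/L$. Block $b$ is joined at random to a subset $O_b\subseteq A$ and has no other neighbors. We now get one map $\Phi_b$ for each block, and $\Phi_b$ annihilates the shares of $A\setminus O_b$.

The first idea is to make these maps compete for the $d^2$ available dimensions. We divide $A$ into about $L$ classes, and choose the sets $O_b$ so that the allowed pairs (class, block) form a dense union of large induced matchings. Along an induced matching, the map of each block annihilates all classes except its own partner. It follows that a typical class has dimension only $d^2/L$ under $\Phi_b$.

The second idea shows that a typical class must have dimension about $n$ under $\Phi_b$. A direct use of minrank gives only $n/L$, the size of the class. However, the sparse-basis method applies to \emph{all} matrices supported on a random graph, and shows that their rank is close to the size of the largest matching in their support. By K\H onig's theorem, after deleting few edges, the vectors $\Phi_b(z_{wv})$ at each $w\in A$ are supported on a set $P_w$, and have nearly full rank on every subset of $P_w$. The dimension of a class is then essentially the size of the union of its sets $P_w$.

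Now suppose that $d\ll n/L$. A typical coordinate must lie in at least $L$ of the sets $P_w$, since otherwise the vertices of $B$ would give sparse matrices with unit diagonal and rank above $d$. We use several random partitions into classes, so that any $L$ vertices meet about $L$ classes in one of them. A typical class of some partition then covers about $n$ coordinates. Thus $d^2/L\gtrsim n$ or $d\gtrsim n/L$, and the choice $L=n^{1/3}$ gives the theorem.

\section{Preliminaries}

Logarithms are in base $2$, $[n]=\{1,\ldots,n\}$, and $n$ is always sufficiently large. We write $N(w)$ for the set of neighbors of a vertex $w$. We fix the parameters
\[
\lambda=36\log n,\qquad k=\lceil(\log n)^{1/4}\rceil,\qquad \kappa=4n^{4/k} \; ,
\]
all of which are at most $2^{O(\log^{3/4}n)}$.

\begin{definition}[Monotone span program~\cite{KW93}]
A \emph{monotone span program} over a field $\F$ consists of a finite-dimensional $\F$-vector space $V$, a nonzero \emph{target} $\tau\in V$, and a subspace $U_w\subseteq V$ for each party $w$. It \emph{accepts} a set $I$ of parties if $\tau\in\sum_{w\in I}U_w$, and \emph{rejects} $I$ otherwise. Its \emph{size} is $\sum_w\dim U_w$.
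\end{definition}

A set $I$ is rejected if and only if some linear functional $\varphi$ satisfies $\varphi(\tau)=1$ and vanishes on $U_w$ for all $w\in I$. We call $\varphi$ a \emph{witness} for $I$.

Given a linear scheme, let $\tau$ be the form that returns the secret, and let $U_w$ be the span of the forms handed to $w$. Accepted sets recover the secret. Rejected sets learn nothing, because adding a multiple of a witness to the dealer's input changes the secret and preserves their shares. So a linear scheme for a graph gives a program, of no larger size, that accepts the edges and rejects the independent sets.

The \emph{support} of a matrix $M$ is the set of positions of its nonzero entries. A \emph{matching} in $M$ is a subset of the support with at most one position in each row and each column, and $\nu(M)$ is the largest size of a matching. A \emph{row (column) basis} is a maximal linearly independent set of rows (columns).

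K\H onig's theorem says that the support of $M$ is covered by a set $P$ of rows and a set $Z$ of columns with $|P|+|Z|=\nu(M)$. Each of these $\nu(M)$ lines contains at most one position of a maximum matching. Hence each contains exactly one, and no position of the matching is covered twice. We use the theorem in the resulting form.

\begin{lemma}[K\H onig]\label{lem_konig}
From any matrix $M$ one can delete at most $\nu(M)$ columns so that the remaining matrix has a matching that meets all of its nonzero rows.
\end{lemma}

\begin{lemma}[Behrend~\cite{Beh46}]\label{lem_behrend}
There is a constant $C$ such that for every $L\ge1$ some set $S\subseteq[L]$ of size at least $L\cdot2^{-C\sqrt{\log L}}$ contains no three distinct numbers in arithmetic progression.
\end{lemma}

To treat all fields at once we use a version of Nelson's extension~\cite{Nel18} of the zero-pattern bound of R\'onyai, Babai and Ganapathy~\cite{RBG01}. We include the short proof.

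\begin{lemma}[Zero patterns over all fields]\label{lem_patterns}
Let $f_1,\ldots,f_N\in\Z[x_1,\ldots,x_m]$ have degree at most $d$, and suppose that the absolute values of the coefficients of each $f_i$ sum to at most $c$, where $c\ge1$. As $\F$ ranges over all fields and $x$ over $\F^m$, the set $\{i: f_i(x)\neq0\}$ takes at most $(Nd+1)^m(1+N\log c)$ values.
\end{lemma}

\begin{proof}
List the values $Y_1,Y_2,\ldots$ in order of non-increasing size, and let $g_j=\prod_{i\in Y_j}f_i$. At a point that realizes $Y_j$, the polynomial $g_j$ is nonzero and all earlier ones vanish. So $g_j$ is not an integer combination of $g_1,\ldots,g_{j-1}$.

View the $g_j$ as vectors in $\Z^D$, where $D=(Nd+1)^m$. Each has Euclidean length at most $c^N$. Starting from the zero lattice, add them one at a time as generators, and consider the covolume of the lattice in its real span. It starts at $1$ and is never below $1$, since its square is a positive integer. At most $D$ steps increase the rank, and each of these multiplies the covolume by at most $c^N$. Every other step divides it by at least $2$. So there are at most $DN\log c$ other steps.
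\end{proof}

\section{The Share Size of a Hard Graph}

We begin with the key lemma of~\cite{GRW16}, in a slightly simplified form. Here a \emph{principal} submatrix is one with the same row and column indices.

\begin{lemma}[A principal submatrix with sparse bases~\cite{GRW16}]\label{lem_grw}
Let $M$ be an $h\times h$ matrix, $h\geq 1$. It has a nonempty principal submatrix $M'$ with the following property: if $M'$ has $\sigma$ nonzero entries, then it has a row basis and a column basis with at most $\sigma\cdot\rk(M)/h$ nonzero entries each.
\end{lemma}

\begin{proof}
Choose a nonempty principal submatrix $M'$, of order $h'$, that minimizes $\rho=\rk(M')/h'$. Then $\rho\le\rk(M)/h$. Any $j$ columns of $M'$ contain a principal submatrix of order $j$, so they have rank at least $\rho j$.

Sort the columns of $M'$ by non-decreasing number of nonzero entries, and pick a basis greedily in this order. The basis has $\rho h'$ columns, at least $\rho j$ of them among the first $j$. So it contains at most a $\rho$ fraction of every suffix of the order. For each $\ell\ge1$, the columns with at least $\ell$ nonzero entries form a suffix. Summing over $\ell$ shows that the basis has at most $\rho\sigma$ nonzero entries. The same argument applies to the rows.
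\end{proof}

Every matrix satisfies $\rk(M)\le\nu(M)$, and the all-ones matrix shows that the gap can be large. Inside a random set of positions, the gap is at most logarithmic.

\begin{lemma}[Rank vs.\ matchings in a random support]\label{lem_hereditary}
Let $|A|,|B|\le n$, and let $R$ be a uniformly random subset of $A\times B$. With probability at least $1-1/n$, for every field $\F$ and every $M\in\F^{A\times B}$ with support in $R$,
\[ \rk(M)\ge\nu(M)/\lambda \; . \]
\end{lemma}

\begin{proof}
For $\sigma\ge1$, consider all $A\times B$ matrices, over all fields, that have $\sigma$ nonzero entries and have a row basis and a column basis with at most $\beta:=\sigma/\lambda$ nonzero entries each. Let $\cY_\sigma$ be the family of their supports. It is empty unless $\beta\ge1$.

Suppose that $M$ violates the conclusion. The rows and columns of a maximum matching, suitably ordered, form a square matrix of order $\nu(M)$ with nonzero diagonal and rank less than $\nu(M)/\lambda$. Apply Lemma~\ref{lem_grw} to it, and pad the resulting nonzero submatrix with zeros. This shows that $R$ contains a member of $\cY_\sigma$ for some $\sigma\ge\lambda$.

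We now count $\cY_\sigma$. Take a matrix $M'$ as in the definition, of rank $r$. Let $X$ be the $|A|\times r$ matrix of its basis columns, $Y$ the $r\times|B|$ matrix of its basis rows, and $K$ their $r\times r$ intersection. We have $M'=XH$ for some $H$, and restricting to the basis rows gives $Y=KH$. Since $Y$ has rank $r$, the matrix $K$ is invertible and $M'=XK^{-1}Y$. Thus $M'$ has the same support as $X\,\mathrm{adj}(K)\,Y$.

There are at most $(n^2+1)^{2\beta}\le n^{6\beta}$ choices for the positions in $A\times B$ of the nonzero entries of the two bases. These positions also determine the indices of the basis rows and columns. Fix them, and treat the at most $2\beta$ nonzero entries as variables. The entries of $X\,\mathrm{adj}(K)\,Y$ are at most $n^2$ integer polynomials of degree at most $n+1$. The absolute values of the coefficients of each sum to at most $r^2(r-1)!\le n^{n+1}$. By Lemma~\ref{lem_patterns}, they have at most $n^{8\beta+4}\le n^{12\beta}$ possible supports. Therefore $|\cY_\sigma|\le n^{18\beta}=2^{\sigma/2}$.

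A fixed set of $\sigma$ positions lies in $R$ with probability $2^{-\sigma}$. So the failure probability is at most $\sum_{\sigma\ge\lambda}2^{-\sigma/2}\le4n^{-18}\le1/n$.
\end{proof}

By padding with zeros, the conclusion also holds for matrices indexed by subsets of $A$ and $B$. The second random ingredient is a short list of labelings of $A$, one of which spreads out any given set. This is the usual list-recovery property of a random code.

\begin{lemma}[Some labeling spreads each set]\label{lem_labels}
Let $|A|=n$ and $1\le L\le n$, and let $\pi_1,\ldots,\pi_k\colon A\to[2L]$ be independent uniformly random maps. With probability at least $1-1/n$, every $\Gamma\subseteq A$ with $|\Gamma|\ge L$ satisfies $|\pi_i(\Gamma)|\ge L/\kappa$ for some $i$.
\end{lemma}

\begin{proof}
We may assume $|\Gamma|=L$ and $L>\kappa$. Let $h=\lfloor L/\kappa\rfloor\le L/2$. If $|\pi_i(\Gamma)|<L/\kappa$, then some $h$ elements of $\Gamma$ carry all the labels that occur on $\Gamma$. This has probability at most
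\[ 2^L\left(\frac{h}{2L}\right)^{L-h}\le2^L\kappa^{-L/2}=n^{-2L/k} \; . \]
It happens for all $i$ with probability at most $n^{-2L}$, and there are at most $n^L$ sets $\Gamma$.
\end{proof}

We can now describe the graph. The relation between labels and blocks is the one used by Ruzsa and Szemer\'edi~\cite{RS78} to build dense graphs from large induced matchings.

\begin{definition}[The graph $G_{n,t}$]\label{def_graph}
Let $1\le t\le n^{2/3}$ be an integer, let $L=\lfloor n/t\rfloor$, and take $S\subseteq[L]$ from Lemma~\ref{lem_behrend}. Let $|A|=n$, and let $B$ be the disjoint union of blocks $B_1,\ldots,B_L$ of size $t$. Given $R\subseteq A\times B$ and $\pi_1,\ldots,\pi_k\colon A\to[2L]$, put
\[ O_b=\{u\in A:\ \pi_i(u)-b\in S\text{ for all }i\in[k]\} \; . \]
The bipartite graph $G_{n,t}$ has sides $A$ and $B$ and edge set
\[ E=R\cap\bigcup_{b\in[L]}(O_b\times B_b) \; . \]
\end{definition}

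Choose $R$ and the $\pi_i$ independently and uniformly. Each pair in $A\times B$ is then an edge with probability
\[ p=\frac12\left(\frac{|S|}{2L}\right)^k\ge2^{-O(\log^{3/4}n)} \; . \]
The ratio $|E|/(nLt)$ lies in $[0,1]$ and has mean $p$, so with probability at least $p/2>2/n$ we have
\begin{equation}\label{eq_edges}
|E|\ge\frac p2\cdot nLt \; .
\end{equation}
From now on we fix an outcome that satisfies \eqref{eq_edges} and the conclusions of Lemmas~\ref{lem_hereditary} and~\ref{lem_labels}.

Call an independent set $I$ \emph{local} if $I\cap B$ is contained in a single block. For the next three lemmas, fix a monotone span program over any field $\F$ that accepts every edge and rejects every local independent set. Write $s_w=\dim U_w$, and let $s=\sum_w s_w>0$ be its size. For each edge $(u,v)\in E$ fix a vector $z_{uv}$ with
\[ z_{uv}\in U_u\qquad\text{and}\qquad\tau-z_{uv}\in U_v \; . \]
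The first lemma is the only place where rejection is used.

\begin{lemma}[One linear map for each block]\label{lem_maps}
For each $b\in[L]$ there is a linear map $\Phi_b\colon V\to\F^A$ such that:
\begin{enumerate}
\item[(a)] $\Phi_b(\tau)=0$, and $\Phi_b(U_w)=0$ for every $w\in A\setminus O_b$;
\item[(b)] for every edge $(w,v)$ with $v\in B_b$, the vector $\Phi_b(z_{wv})$ lies in $\Phi_b(U_v)$, is supported on $N(v)$, and has a $1$ in coordinate $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets
\[ (A\setminus O_b)\cup B_b\qquad\text{and}\qquad(A\setminus O_b)\cup\{u\}\cup(B_b\setminus N(u))\quad\text{for }u\in O_b \]
are local independent sets. Let $\varphi_b$ and $\varphi_{b,u}$ be witnesses for them. Define coordinate $u$ of $\Phi_b$ to be $\varphi_b-\varphi_{b,u}$ if $u\in O_b$, and zero otherwise. Part (a) is immediate.

For (b), note that $\Phi_b(z_{wv})=\Phi_b(z_{wv}-\tau)\in\Phi_b(U_v)$. If $u\in O_b\setminus N(v)$, then both $\varphi_b$ and $\varphi_{b,u}$ vanish on $U_v$, which proves the claim about the support. Finally, $w\in O_b$. We have $\varphi_b(z_{wv})=\varphi_b(\tau)=1$ because $\varphi_b$ vanishes on $U_v$, and $\varphi_{b,w}(z_{wv})=0$ because $\varphi_{b,w}$ vanishes on $U_w$.
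\end{proof}

Next we show that, once a few edges are discarded, the edges at a typical label class have small dimension under $\Phi_b$. The first half of the proof is a standard matroid sampling argument (see, e.g.,~\cite{Kar98}). The second half uses the induced matchings.

\begin{lemma}[Label classes have small dimension]\label{lem_upper}
There is a set $E_1\subseteq E$ with $|E\setminus E_1|\le Ls$ such that the spaces
\[ W_{i,a,b}=\spn\{\Phi_b(z_{wv}):\ (w,v)\in E_1,\ \pi_i(w)=a\} \]
satisfy, for every $i\in[k]$,
\[ \sum_{a\in[2L]}\ \sum_{b\in[L]}\dim W_{i,a,b}\le2s \; . \]
\end{lemma}

\begin{proof}
Put each vertex of $B$ into a set $T$ independently with probability $1/L$. Call an edge $(w,v)$ \emph{free} if
\[ z_{wv}\notin\spn\{z_{wv'}:\ v'\in T\cap N(w),\ v'\neq v\} \; . \]
This event is independent of the event $v\in T$. For fixed $w$, the vectors of the free edges $(w,v)$ with $v\in T$ are linearly independent in $U_w$, so there are at most $s_w$ of them. Hence the expected number of free edges at $w$ is at most $Ls_w$. The expectation of
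\[ \frac1L\cdot\#\{\text{free edges}\}+L\sum_{v\in T}s_v \]
is therefore at most $\sum_{w\in A}s_w+\sum_{v\in B}s_v=s$. Fix $T$ for which this quantity is at most $s$, and let $E_1$ consist of the edges that are not free. Then $|E\setminus E_1|\le Ls$ and $\sum_{v\in T}s_v\le s/L$.

Fix $i$. For $v\in T$ and $a\in[2L]$ let
\[ K_{v,a}=\spn\{z_{wv}-\tau:\ w\in N(v),\ \pi_i(w)=a\}\subseteq U_v \; . \]
By the definition of $E_1$, and since $\Phi_b(\tau)=0$,
\begin{equation}\label{eq_contain}
W_{i,a,b}\subseteq\sum_{v\in T}\Phi_b(K_{v,a}) \; .
\end{equation}
If $a-b\notin S$, then no vertex $w$ with $\pi_i(w)=a$ is in $O_b$. Lemma~\ref{lem_maps}(a) then gives
\begin{equation}\label{eq_kill}
\Phi_b(K_{v,a})=0\qquad\text{whenever }a-b\notin S \; .
\end{equation}

Group the pairs $(a,b)$ with $a-b\in S$ by the value of $c=2b-a$. Since $c=b-(a-b)$ lies between $1-L$ and $L-1$, there are fewer than $2L$ groups. The pairs in one group have the form $(a_j,b_j)=(c+2x_j,\,c+x_j)$ for distinct $x_1,\ldots,x_r\in S$. For $\ell\neq j$ we have $a_\ell-b_j=2x_\ell-x_j\notin S$, because $x_j,\,x_\ell,\,2x_\ell-x_j$ is an arithmetic progression. By \eqref{eq_kill}, the map $(\Phi_{b_1},\ldots,\Phi_{b_r})$ sends the subspace $\sum_jK_{v,a_j}$ of $U_v$ onto $\bigoplus_j\Phi_{b_j}(K_{v,a_j})$. Hence
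\[ \sum_{j=1}^r\dim\Phi_{b_j}(K_{v,a_j})\le s_v \; . \]
Sum over the groups and over $v\in T$, and apply \eqref{eq_contain} and \eqref{eq_kill}. The total is at most $2L\sum_{v\in T}s_v\le2s$.
\end{proof}

The next lemma bounds the same dimensions from below, and this is where the sparse-basis method enters. It replaces the dimension of a sum of spaces by the size of a union of sets. We apply Lemma~\ref{lem_hereditary} twice, first to bound the number of deleted edges and then to bound a rank.

\begin{lemma}[Dimension is at least the size of a union]\label{lem_lower}
There are a set $E_2\subseteq E_1$ with $|E_1\setminus E_2|\le\lambda Ls$, and sets $P_{b,w}\subseteq A$ for $b\in[L]$ and $w\in A$, such that:
\begin{enumerate}
\item[(a)] if $(w,v)\in E_2$ and $v\in B_b$, then $\Phi_b(z_{wv})$ is supported on $P_{b,w}$;
\item[(b)] for all $i,a,b$,
\[ \Bigl|\bigcup_{w:\,\pi_i(w)=a}P_{b,w}\Bigr|\le\lambda\cdot\dim W_{i,a,b} \; . \]
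\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b$ and $w$. Consider the matrix with rows indexed by $A$ that has the column $\Phi_b(z_{wv})$, indexed by $v$, for each $v\in B_b$ with $(w,v)\in E_1$. Its columns lie in $\Phi_b(U_w)$, so its rank is at most $s_w$. By Lemma~\ref{lem_maps}(b), its support is contained in $E\subseteq R$. By Lemma~\ref{lem_hereditary}, its largest matching has size at most $\lambda s_w$.

Delete at most $\lambda s_w$ columns as in Lemma~\ref{lem_konig}. Call the remaining matrix $M_{b,w}$, and let $P_{b,w}$ be the set of its nonzero rows. For each deleted column $v$, remove the edge $(w,v)$ from $E_1$. Doing this for all $b$ and $w$ removes at most $\lambda Ls$ edges. Let $E_2$ be what remains. Part (a) holds by construction.

For (b), list the vertices with $\pi_i(w)=a$ as $w_1,w_2,\ldots$, and let
\[ Q_j=P_{b,w_j}\setminus\bigcup_{\ell<j}P_{b,w_\ell} \; . \]
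Let $H_j\subseteq W_{i,a,b}$ be the span of the columns of $M_{b,w_1},\ldots,M_{b,w_j}$, with $H_0=0$. Every vector in $H_{j-1}$ vanishes on the coordinates in $Q_j$. On the other hand, the rows of $M_{b,w_j}$ indexed by $Q_j$ form a matrix that is supported in $R$ and has a matching of size $|Q_j|$. By Lemma~\ref{lem_hereditary}, its rank is at least $|Q_j|/\lambda$. Therefore $\dim H_j-\dim H_{j-1}\ge|Q_j|/\lambda$, and summing over $j$ proves (b).
\end{proof}

We now combine the two estimates to prove the main result.

\begin{theorem}\label{thm_main}
Let $1\le t\le n^{2/3}$. Over every field, a monotone span program that accepts all edges of $G_{n,t}$ and rejects all local independent sets has size at least
\[ nt\cdot2^{-O(\log^{3/4}n)} \; , \]
where the implied constant is absolute. In particular, the bound holds if the program accepts all edges and rejects all independent sets with at most $t$ vertices in $B$.
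\end{theorem}

\begin{proof}
We bound $|E_2|$ in terms of the size $s$. For $b\in[L]$ and $u\in A$ let
\[ \Gamma_b(u)=\{w\in A:\ u\in P_{b,w}\} \; . \]
Call the pair $(b,u)$ \emph{heavy} if $|\Gamma_b(u)|\ge L$, and \emph{light} otherwise. An edge $(u,v)\in E_2$ with $v\in B_b$ is called heavy or light according to the pair $(b,u)$.

We first count the heavy edges. A vertex $u$ belongs to $\bigcup_{w:\pi_i(w)=a}P_{b,w}$ exactly when $a\in\pi_i(\Gamma_b(u))$. So Lemmas~\ref{lem_lower}(b) and~\ref{lem_upper} give
\[
\sum_{b,u}\ \sum_{i=1}^k|\pi_i(\Gamma_b(u))|
=\sum_{i,a,b}\Bigl|\bigcup_{w:\,\pi_i(w)=a}P_{b,w}\Bigr|
\le\lambda\sum_{i,a,b}\dim W_{i,a,b}\le2k\lambda s \; .
\]
By Lemma~\ref{lem_labels}, each heavy pair contributes at least $L/\kappa$ to the left-hand side. So there are at most $2k\kappa\lambda s/L$ heavy pairs, and each accounts for at most $t$ edges. Since $t\le n^{2/3}$, we have $L\ge n/(2t)\ge\sqrt t/2$, that is, $t\le4L^2$. The number of heavy edges is therefore at most $8k\kappa\lambda Ls$.

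We next count the light edges. Fix $v\in B_b$, and let $D$ be the set of all $u$ for which $(u,v)$ is a light edge of $E_2$. Consider the $D\times D$ matrix whose entry $(u,w)$ is coordinate $u$ of $\Phi_b(z_{wv})$. By Lemma~\ref{lem_maps}(b), it has unit diagonal and rank at most $s_v$. By Lemma~\ref{lem_lower}(a), its row $u$ is supported on $\Gamma_b(u)$, so every row has fewer than $L$ nonzero entries. No column is zero, so the supports of the rows in a row basis cover $D$. Hence $|D|\le Ls_v$. Summing over $v$, there are at most $Ls$ light edges.

Adding the edges discarded in Lemmas~\ref{lem_upper} and~\ref{lem_lower}, and using \eqref{eq_edges}, we obtain
\[
\frac p2\cdot nLt\ \le\ |E|\ \le\ Ls+\lambda Ls+8k\kappa\lambda Ls+Ls \; .
\]
Thus
\[
s\ \ge\ \frac{p}{2(2+\lambda+8k\kappa\lambda)}\cdot nt\ \ge\ nt\cdot2^{-O(\log^{3/4}n)} \; . \qedhere
\]
\end{proof}

Apply the theorem with $\lfloor n/2\rfloor$ in place of $n$ and with the largest allowed $t$, and add isolated vertices to reach exactly $n$ vertices. This gives the precise form of Theorem~\ref{thm_informal}.

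\begin{corollary}\label{cor_main}
For every sufficiently large $n$ there is an $n$-vertex bipartite graph with the following property. Over every field, every monotone span program that accepts its edges and rejects its independent sets has size at least
\[ n^{5/3}\cdot2^{-O(\log^{3/4}n)} \; . \]
The same bound holds for the total share size of every linear secret-sharing scheme for this graph.
\end{corollary}

\subsection{Tightness of Theorem~\ref{thm_main}}\label{sec_tight}

For local independent sets, the bound of Theorem~\ref{thm_main} is optimal up to a factor of $n^{o(1)}$ throughout the range $\sqrt n\le t\le n^{2/3}$. The matching construction is essentially the protocol of Gay, Kerenidis and Wee~\cite{GKW15}, with its groups chosen to cut across the blocks.

\begin{theorem}\label{thm_tight}
Let $\sqrt n\le t\le n^{2/3}$. Over every field there is a monotone span program of size at most $2nt$ that accepts all edges of $G_{n,t}$ and rejects all local independent sets.
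\end{theorem}

\begin{proof}
Partition $B$ into groups $C_1,\ldots,C_t$, each containing one vertex from every block. Let $V$ have the basis $\tau$, $x_1,\ldots,x_t$ and $(y_v)_{v\in B}$. For $u\in A$, and for $v\in C_j$, set
\[
U_u=\spn\Bigl\{\tau+x_\ell+\sum_{v'\in C_\ell\setminus N(u)}y_{v'}:\ \ell\in[t]\Bigr\},
\qquad
U_v=\spn\bigl(\{x_j\}\cup\{y_{v'}:\ v'\in C_j\setminus\{v\}\}\bigr) \; .
\]
The size is at most $nt+nL\le2nt$. If $(u,v)$ is an edge and $v\in C_j$, then the $j$th generator of $U_u$ differs from $\tau$ by a vector of $U_v$. So the edge is accepted.

A local independent set $I$ meets each group at most once. Put $\varphi(\tau)=1$. For each $j$, put $\varphi(y_v)=-1$ if $I\cap C_j=\{v\}$, and put $\varphi(x_j)=-1$ if $I\cap C_j$ is empty. Let $\varphi$ vanish on the other basis vectors. Then $\varphi$ vanishes on $U_v$ for $v\in I\cap B$. It also vanishes on $U_u$ for $u\in I\cap A$, because $u$ has no neighbor in $I$. So $\varphi$ is a witness for $I$.
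\end{proof}

A lower bound with a larger exponent therefore needs other graphs, or independent sets that meet several blocks. Whether some graph requires linear schemes of total share size $n^{2-o(1)}$ remains open.

\end{document}
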